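\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{ass}[theorem]{Assumption}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cN{\mathcal N}
\def\cE{\mathcal E}
\def\sg{\mathsf g}
\def\sG{\mathsf G}

\begin{document}
\title{\bfseries The sharp uniqueness exponent for energy solutions of structurally and strongly damped wave equations on $\R^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine for which growth exponents $p$ of $g$ the energy solutions of
$u_{tt}-\Delta u+(-\Delta)^\alpha u_t+u_t+u+g(u)=f(x)$ on $\R^N$ are unique, where $\alpha\in(1/2,1]$. Uniqueness was known for $p<p_\alpha=\frac{N+4\alpha}{(N-4\alpha)^+}$. We prove that: (i) for every $p$, all energy solutions are continuous in the energy space and satisfy the energy equality; (ii) uniqueness still holds at $p=p_\alpha$; (iii) for every $p>p_\alpha$, if $g$ is asymptotic to a defocusing power, then each initial datum in a dense subset of the energy space has a continuum of energy solutions. The last statement holds for every $f\in L^2$, including $f=0$. Its proof rests on the fact that an array of narrow spikes in the initial displacement acts on larger scales as a time-dependent force, and that this force can be prescribed to any accuracy.
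\end{abstract}

\noindent\textbf{Keywords}: Structural damping; strong damping; supercritical nonlinearity; energy equality; non-uniqueness.

\noindent\textbf{2020 Mathematics Subject Classification:} Primary: 35A02, 35L71; Secondary: 35B27, 35B33, 35R11.

\section{Introduction}

This paper is concerned with the uniqueness of finite energy solutions to the problem
\begin{align}
&u_{tt}-\Delta u+(-\Delta)^\alpha u_t+u_t+u+g(u)=f(x),\quad (t,x)\in\R^+\times\R^N,\label{1.1}\\
&u(0)=u_0,\quad u_t(0)=u_1,\label{1.2}
\end{align}
where $\alpha\in(1/2,1]$ and the typical nonlinearity is $g(u)=|u|^{p-1}u$. The damping is called structural if $\alpha<1$ and strong if $\alpha=1$. The energy space is $\cH=(H^1\cap L^{p+1})\times L^2$.

For a long time the theory of such equations in the energy space stopped at the Sobolev exponent $\frac{N+2}{N-2}$ (cf. \cite{CC}). Kalantarov and Zelik \cite{KZ} found that this exponent is not a real obstacle. In bounded domains of $\R^3$ they proved uniqueness, and constructed attractors, for arbitrary polynomial growth when $\alpha\in[3/4,1]$. For $\alpha\in(1/2,3/4)$ the known range is $p<\frac{3+4\alpha}{3-4\alpha}$; see the table in Savostianov and Zelik \cite{SZ1}. In general dimension, Chueshov \cite{Ch} treated $\alpha=1$ with $p<\frac{N+4}{(N-4)^+}$, and Yang, Ding and Li \cite{YDL} treated $\alpha\in(1/2,1)$ with
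\[p<p_\alpha\equiv\frac{N+4\alpha}{(N-4\alpha)^+}.\]
Both papers deal with bounded domains and include Kirchhoff terms. Chen, Ding and Yang \cite{CDY} obtained well-posedness and global attractors for \eqref{1.1} on $\R^N$ in the same range.

These results leave open whether $p_\alpha$ is a property of the equation or, like the Sobolev exponent before it, only of the method. At small scales the dominant part of \eqref{1.1} is
\begin{equation}\label{1.3}
u_{tt}+(-\Delta)^\alpha u_t+|u|^{p-1}u=0,
\end{equation}
and $p_\alpha$ is the energy-critical exponent of \eqref{1.3}. Scaling alone decides nothing, since the nonlinearity is monotone: the equation $u_t+(-\Delta)^\alpha u+|u|^{p-1}u=0$ is well-posed for every $p$. To lose uniqueness one needs a solution that is unstable at all small scales. Moreover, since $f$ does not depend on time, one cannot prescribe such a solution and call its residual the force.

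We overcome this difficulty in three steps. First we allow a time-dependent force in \eqref{1.3} and build a self-similar train of short pulses. Each pulse multiplies a small perturbation by about $-4$ and passes it to the next scale. Next we remove the force. A tall narrow spike in $u_0$ is overdamped, and while it relaxes it acts on its surroundings as a point force. By Wiener's $L^2$ theorem, suitable arrays of spikes reproduce the required force up to a small error. Finally, a shooting argument, which tolerates this error and the lower order terms of \eqref{1.1}, produces distinct solutions.

The outcome is that $p_\alpha$ is the exact threshold. More precisely:

(i) for every $p>1$, each energy solution belongs to $C([0,T];\cH)$ and satisfies the energy equality; (see Theorem \ref{T1})

(ii) problem \eqref{1.1}-\eqref{1.2} is well-posed in $\cH$ for $p\leqslant p_\alpha$, the endpoint included; (see Theorem \ref{T1})

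(iii) if $p>p_\alpha$ and $g$ is asymptotic to a power, then for every $f\in L^2$ there is a dense set of data in $\cH$, each of which has a continuum of global energy solutions. (see Theorem \ref{T2})

In $\R^3$, statement (iii) covers all $\alpha\in(1/2,3/4)$ and $p>\frac{3+4\alpha}{3-4\alpha}$. For the strongly damped equation it covers all $N\geqslant5$ and $p>\frac{N+4}{N-4}$. Thus the absence of a critical exponent found in \cite{KZ} is a low-dimensional phenomenon.

Several ideas below have a history in fluid dynamics. Non-uniqueness through instability in self-similar variables was proposed by Jia and \v Sver\'ak \cite{JS}. It was realized with a force by Vishik \cite{V} and by Albritton, Bru\'e and Colombo \cite{ABC}, and without a force, with computer assistance, by Hou, Wang and Yang \cite{HWY}. Small-scale components of the data that later drive larger scales are used by Palasek \cite{P} and by Coiculescu and Palasek \cite{CP}; see also the recent cascade construction \cite{HQSZ}. For linear hyperbolic equations, non-uniqueness caused by coefficients oscillating in time appears in \cite{CJS}. Our arrays of spikes recall the perforated domains of Cioranescu and Murat \cite{CM}, and the shooting argument is of Wa\.zewski type. A different kind of non-uniqueness, for rough solutions of undamped wave equations with derivative nonlinearities, was obtained by convex integration in \cite{QZ}.

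Section \ref{S2} proves (i) and (ii). Section \ref{S3} collects three lemmas on the fractional Laplacian. The pulses are constructed in Section \ref{S4} and the spikes in Section \ref{S5}. Section \ref{S6} proves (iii).

\section{Energy equality and well-posedness}\label{S2}

We write
\[L^q=L^q(\R^N),\quad H^s=H^s(\R^N),\quad \int=\int_{\R^N},\quad \|\cdot\|_q=\|\cdot\|_{L^q},\quad\|\cdot\|=\|\cdot\|_2,\quad A=(-\Delta)^\alpha,\]
and $\R^N_*=\R^N\setminus\{0\}$. The $L^2$ product and duality pairings are denoted by $(\cdot,\cdot)$. For a function $v(t,x)$ and $0<T\leqslant\infty$ we put
\[[v]_T(x)=\Big(\int_0^T|v(t,x)|^2dt\Big)^{1/2}.\]

\begin{ass}\label{A}
$\alpha\in(1/2,1]$, $p>1$, $f\in L^2$, $g\in C^1(\R)$, $g(0)=0$, and
\[C_1|s|^{p-1}-C_0\leqslant g'(s)\leqslant C(1+|s|^{p-1}),\quad\text{with } C_1>0,\ 0\leqslant C_0<1.\]
\end{ass}

\begin{rmk}
This is the supercritical hypothesis of \cite{CDY} without the upper bound on $p$. Put $\sg(s)=s+g(s)$ and $\sG(s)=\int_0^s\sg$. Then $\sg'(s)\sim1+|s|^{p-1}$ and $\sG(s)\sim s^2+|s|^{p+1}$.
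\end{rmk}

An \emph{energy solution} on $[0,T]$ is a distributional solution of \eqref{1.1}-\eqref{1.2} with $(u,u_t)\in C_w([0,T];\cH)$ and $u_t\in L^2(0,T;H^\alpha)$. It is \emph{global} if this holds for all $T$. Its energy is
\[E(t)=\tfrac12\|u_t\|^2+\tfrac12\|\nabla u\|^2+\int\sG(u)\,dx-(f,u).\]

Let $\sg_k(s)=\sg(\max\{-k,\min\{s,k\}\})$ and $\sG_k(s)=\int_0^s\sg_k$. For $F\in L^1(\R^+;L^2)$ and $(u_0,u_1)\in\cH$ consider the auxiliary problem
\begin{equation}\label{aux}
u_{tt}-\Delta u+Au_t+u_t+\sg_k(u)=f+F,\qquad (u,u_t)(0)=(u_0,u_1).
\end{equation}
Since $\sg_k$ is globally Lipschitz, the linear theory gives a unique global solution with $(u,u_t)\in C([0,T];H^1\times L^2)$ and $u_t\in L^2(0,T;H^\alpha)$. It depends continuously on $F$. The multiplier $\phi u_t$ may be used for any $\phi(x)$ that is bounded together with its derivatives.

\begin{lem}\label{Lex}
Let $u^i$ solve \eqref{aux} with $k_i\to\infty$ and $F_i\to0$ in $L^1(\R^+;L^2)$. Then a subsequence converges in $L^2_{loc}([0,\infty)\times\R^N)$ to a global energy solution.
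\end{lem}

\begin{proof}
We have $0\leqslant\sG_k\leqslant\sG$ and $|\sg_k|^{1+1/p}\leqslant C(1+\sG_k)$. The multiplier $u^i_t$ bounds $(u^i,u^i_t)$ in $L^\infty(0,T;H^1\times L^2)$, $u^i_t$ in $L^2(0,T;H^\alpha)$ and $\sG_{k_i}(u^i)$ in $L^\infty(0,T;L^1)$. So a subsequence converges in $L^2_{loc}$ and a.e. to some $u$, and $\sg_{k_i}(u^i)\to\sg(u)$ in $L^1_{loc}$ by Vitali's theorem. Fatou's lemma gives $u\in L^\infty(0,T;L^{p+1})$. The equation and the data pass to the limit, and weak continuity follows from the equation.
\end{proof}

\begin{theorem}\label{T1}
Let Assumption \ref{A} hold. For each $(u_0,u_1)\in\cH$ there is a global energy solution. Moreover:

\noindent(i) (Energy equality) Every energy solution satisfies $(u,u_t)\in C([0,T];\cH)$ and
\begin{equation}\label{EE}
E(t)+\int_0^t\big(\|A^{1/2}u_t\|^2+\|u_t\|^2\big)d\tau=E(0),\quad t\in[0,T].
\end{equation}
(ii) (Well-posedness) If $p\leqslant p_\alpha$, the energy solution is unique, and $(u_0,u_1)\mapsto(u,u_t)(t)$ is continuous in $\cH$ for each $t$.
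\end{theorem}

\begin{proof}
Existence follows from Lemma \ref{Lex}.

(i) We first show that $u\in L^2(0,T;H^{2-\alpha})$, adapting the extra regularity argument of \cite{SZ2}. This is trivial for $\alpha=1$. For $\alpha<1$ let $D_yu=u(\cdot+y)-u$, and multiply the equation for $D_yu$ by $D_yu$. As $\sg$ is increasing,
\[\int_0^T\|\nabla D_yu\|^2dt\leqslant\int_0^T\big(\|D_yu_t\|^2+(D_yf,D_yu)\big)dt-\Big((D_yu_t,D_yu)+\tfrac12\|(1+A)^{1/2}D_yu\|^2\Big)\Big|_0^T.\]
Integrate over $|y|>\epsilon$ against $|y|^{-N-2+2\alpha}dy$. This replaces each pair of differences by a nonnegative Fourier multiplier that increases to $c|\xi|^{2-2\alpha}$ as $\epsilon\to0$. The right side stays bounded, because $2-2\alpha<1$ and $(u,u_t)$ is bounded in $H^1\times L^2$. This proves the claim. Hence
\[u_{tt}+\sg(u)+\Xi=0,\qquad \Xi=Au_t+u_t-\Delta u-f\in L^2(0,T;H^{-\alpha}).\]

Let $w=[u_t]_T\in L^2$ and $\zeta_k=\min\{1,(2-w/k)^+\}$. This cut-off does not depend on time. The map $v\mapsto\min\{1,(2-\|v\|_{L^2(0,T)}/k)^+\}v$ is Lipschitz on $L^2(0,T)$, uniformly in $k$. Therefore $\zeta_ku_t$ is bounded in $H^\alpha(\R^N;L^2(0,T))=L^2(0,T;H^\alpha)$, and it converges weakly there to $u_t$.

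With an even mollifier $\rho_\epsilon$, as in \cite{St}, use the multiplier
\[\varphi(t)=\zeta_k\int_0^T\rho_\epsilon(t-\tau)u_t(\tau)d\tau\in C^1([0,T];H^\alpha\cap L^\infty).\]
Since $\rho'_\epsilon$ is odd, $\int_0^T(u_t,\varphi_t)dt=0$. By weak continuity, $\int_0^T(u_{tt},\varphi)dt\to\frac12\int\zeta_ku_t^2dx\big|_0^T$ as $\epsilon\to0$. From $|u|\leqslant|u_0|+\sqrt Tw$ we get
\[\int_0^T|\sg(u)\varphi|dt\leqslant C(|u_0|+|u_0|^p+w+w^p)\,w\,1_{\{w\leqslant2k\}}\in L^1,\]
so dominated convergence applies to the nonlinear term. Thus
\[\int\zeta_k\big(\tfrac12u_t^2+\sG(u)\big)dx\Big|_0^T+\int_0^T(\Xi,\zeta_ku_t)dt=0.\]
Let $k\to\infty$. A Fourier truncation shows that $\int_0^T(-\Delta u,u_t)dt=\frac12\|\nabla u\|^2\big|_0^T$. This gives \eqref{EE} at time $T$, and the same proof works at every $t\leqslant T$.

For small $c>0$ the function $\sG(s)-c|s|^{p+1}$ is convex and nonnegative. So the four functions
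\[\tfrac12\|u_t\|^2,\quad\tfrac12\|\nabla u\|^2,\quad c\|u\|_{p+1}^{p+1},\quad\int\big(\sG(u)-c|u|^{p+1}\big)dx\]
are lower semicontinuous in $t$. Their sum is continuous by \eqref{EE}, hence each is continuous. Weak continuity and uniform convexity give $(u,u_t)\in C([0,T];\cH)$.

(ii) The difference $z=u-v$ of two solutions satisfies $z_{tt}+(1+A)z_t-\Delta z+\mathcal Vz=0$, where $0\leqslant\mathcal V\leqslant C(1+|u|^{p-1}+|v|^{p-1})$. As in \cite{KZ,CDY}, use the multiplier $(1+A)^{-1}z_t+\frac12z$. The functional
\[\mathcal L=\tfrac12\|(1+A)^{-1/2}z_t\|^2+\tfrac12\|(1+A)^{-1/2}\nabla z\|^2+\tfrac12(z_t,z)+\tfrac14\|(1+A)^{1/2}z\|^2\]
is equivalent to $\|z\|^2_{H^\alpha}+\|z_t\|^2_{H^{-\alpha}}$, and
\[\frac{d\mathcal L}{dt}+\tfrac12\|z_t\|^2\leqslant\tfrac12\int\mathcal V\,|(1+A)^{-1}z_t|^2dx.\]
By (i), the orbits of $u$ and $v$ on $[0,T]$ are compact in $L^{p+1}$. So for each $\epsilon>0$ we have $\mathcal V\leqslant C(\epsilon)+\mathcal V_1$ with $\sup_t\|\mathcal V_1\|_{(p+1)/(p-1)}\leqslant\epsilon$. As $H^{2\alpha}\hookrightarrow L^{p+1}$ for $p\leqslant p_\alpha$, the right side is at most $C\epsilon\|z_t\|^2+C(\epsilon)\mathcal L$. Gronwall's lemma gives uniqueness.

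If the data converge in $\cH$, the compactness argument of Lemma \ref{Lex} and uniqueness give weak convergence of the solutions at each time. Equality \eqref{EE} and lower semicontinuity, used as in (i), make the convergence strong.
\end{proof}

\section{Estimates for the fractional Laplacian}\label{S3}

From now on $N>4\alpha$ and $p>p_\alpha$. Put
\[a=\frac{4\alpha}{p-1},\quad b=a+\alpha,\quad \nu=N-2\alpha-a,\quad g_0(s)=|s|^{p-1}s,\quad G_0(s)=\frac{|s|^{p+1}}{p+1}.\]
The condition $p>p_\alpha$ says exactly that
\begin{equation}\label{super}
a(p+1)=2a+4\alpha<N,\quad\text{i.e.,}\quad 2b<N-2\alpha .
\end{equation}
In particular $\nu>1$. Let
\[\Theta(x)=(1+|x|^2)^{\alpha-N/2},\qquad\varrho(x)=(1+|x|^2)^{-\alpha-N/2}.\]
Then $\Theta\in L^2$ and $\Theta^p\leqslant\varrho$. Since $|A\varphi|\leqslant C\varrho$ for $\varphi\in C_0^\infty$, the distribution $Aw$ is defined for $w\in L^1(\varrho\,dx)$. We denote by $A^{-1}$ the convolution with the Riesz kernel $c_N|x|^{2\alpha-N}$. We use the classical identities (cf. \cite{Lieb,Stein})
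\begin{equation}\label{riesz}
A\Theta=c\varrho\ \ (c>0),\quad A^{-1}A\Theta=\Theta,\quad A^{-1}|x|^{-\gamma-2\alpha}=c_\gamma|x|^{-\gamma}\quad(0<\gamma<N-2\alpha).
\end{equation}
For such $\gamma$ and any $L>1$, summing geometric series gives
\begin{equation}\label{sum}
\sum_{n\in\Z}L^{n\gamma}\Theta(L^nx)\sim|x|^{-\gamma},\qquad\sum_{n\in\Z}L^{n(\gamma+2\alpha)}\varrho(L^nx)\sim|x|^{-\gamma-2\alpha}.
\end{equation}
A \emph{bubble} is a positive multiple of
\[\psi_{x_0,\ell}(x)=c_N(\ell^2+|x-x_0|^2)^{\alpha-N/2},\quad\ell>0.\]
As $\ell\to0$, $\psi_{x_0,\ell}$ increases to the Riesz kernel centered at $x_0$, while $A\psi_{x_0,\ell}=c\ell^{-N}\varrho((x-x_0)/\ell)$ is an approximate identity. Hence, for $w\in L^1(\varrho\,dx)$,
\begin{equation}\label{leb}
\lim_{\ell\to0}\int wA\psi_{x_0,\ell}\,dx=w(x_0)\quad\text{for a.e. }x_0.
\end{equation}
We fix a smooth radially nonincreasing function $\zeta$, equal to $1$ for $|x|\leqslant1$ and to $0$ for $|x|\geqslant2$.

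\begin{lem}\label{Lpos}
Let $\psi$ be a bubble. Let $h\not\equiv0$ be the sum of a nonnegative constant and finitely many bubbles. Then, for $v\in H^\alpha$ and $R>0$,
\[2\Big(Av,\frac\psi hv\Big)\geqslant\int v^2\Big(\frac{A\psi}h+\frac{\psi Ah}{h^2}\Big)dx,\qquad\|v\|^2_{H^\alpha(|x|<R)}\leqslant C(R)(Av,\Theta v).\]
\end{lem}

\begin{proof}
All the weights, and the gradient of $\psi/h$, are bounded. So we may take $v\in C_0^\infty$. The function $(v,h)\mapsto v^2/h$ is convex for $h>0$. As in \cite{CoCo}, the singular integral formula for $A$ (or the chain rule if $\alpha=1$) gives
\[A(v^2/h)\leqslant2(v/h)Av-(v/h)^2Ah.\]
Integrating against $\psi$ proves the first inequality. For the second, use $vAv=\frac12A(v^2)+\Gamma(v)$, where $\Gamma(v)=c\int|v(x)-v(y)|^2|x-y|^{-N-2\alpha}dy$ if $\alpha<1$ and $\Gamma(v)=|\nabla v|^2$ if $\alpha=1$. Integrate against $\Theta$ and recall that $A\Theta>0$.
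\end{proof}

\begin{lem}\label{Lpot}
Let $0<\gamma<N-2\alpha$, $|w|\leqslant C|x|^{-\gamma}$, $0\leqslant Z\leqslant C|x|^{-\gamma-2\alpha}$ and $0\leqslant P\in L^1_{loc}(\R^N_*)$. If $Aw+P\leqslant Z$ in $\mathcal D'(\R^N_*)$, then $w+A^{-1}P\leqslant A^{-1}Z$ a.e.
\end{lem}

\begin{proof}
Let $\psi=\psi_{x_0,\ell}$ and test with $\psi\,(\zeta(\cdot/R)-\zeta(\cdot/r))$, where $r<1<R$. We have
\begin{equation}\label{cut}
|A(\psi\zeta(\cdot/r))|\leqslant Cr^{-2\alpha}\varrho(x/r),\qquad|A(\psi(1-\zeta(\cdot/R)))|\leqslant CR^{-N}\varrho(x/R).
\end{equation}
The first bound follows by scaling, and so does the second for $|x|\leqslant4R$. For $|x|>4R$, estimate $A\psi$ and $A(\psi\zeta(\cdot/R))$ separately, using $\int_{|x|<2R}\psi\leqslant CR^{2\alpha}$. The integrals of the two bounds against $|w|$ are $O(r^{N-2\alpha-\gamma})$ and $O(R^{-\gamma})$. Letting $r\to0$ and $R\to\infty$ gives $\int(wA\psi+P\psi)\leqslant\int Z\psi$. Now let $\ell\to0$ and use \eqref{leb}.
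\end{proof}

\begin{lem}\label{Lcomp}
Let $D\subset\R^N$ be open. Suppose that $z^i$ and $z^i_t$ are bounded in $L^1((0,T)\times\R^N,\varrho\,dxdt)$, and that $Az^i$ is bounded in $L^1_{loc}([0,T]\times D)$. Then $\{z^i\}$ is precompact in $L^1_{loc}([0,T]\times D)$.
\end{lem}

\begin{proof}
Let $\Pi=c_N|x|^{2\alpha-N}\zeta(x/r)$. Then $A\Pi=\delta_0-\Pi'$, where $\Pi'$ is smooth and $|\Pi'|+|\nabla\Pi'|\leqslant C(r)\varrho$. On a compact subset of $D$ we have $z^i=\Pi*Az^i+\Pi'*z^i$ for small $r$. As $\Pi\in L^1$, translations in $x$ are equicontinuous in $L^1_{loc}$. Translations in $t$ are controlled by $z^i_t$. The Kolmogorov--Riesz theorem applies.
\end{proof}

\section{An unstable train of pulses}\label{S4}

In this section we study the forced equation $u_{tt}+Au_t+g_0(u)=F$ with zero initial velocity. We call $u=u_0+\int_0^tu_t\,d\tau$ a \emph{model solution} on $(0,T)$ with datum $u_0$ and force $F$ if $[u_t]_T\in L^1(\varrho\,dx)$, if $g_0(u)$ and $F$ belong to $L^1_{loc}([0,T]\times\R^N_*)$, and if
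\begin{equation}\label{model}
u_t+A(u-u_0)+\int_0^t(g_0(u)-F)d\tau=0\quad\text{in }\mathcal D'((0,T)\times\R^N_*).
\end{equation}
For a number $L\geqslant8$ to be chosen, \eqref{model} is invariant under the scalings
\[(\cS^nu)(t,x)=L^{-na}u(L^{-2\alpha n}t,L^{-n}x),\qquad\cT^nF=L^{-4\alpha n}\cS^nF,\qquad n\in\Z.\]

Let $\cK(t,\cdot)$ be the kernel of $\int_0^te^{-\tau A}d\tau$, with $\cK=0$ for $t\leqslant0$. It is smooth and positive for $t>0$, $x\ne0$, and
\begin{equation}\label{ker}
\cK(t,x)\leqslant c_N|x|^{2\alpha-N},\qquad\int\cK(t,x)dx=t\quad(t>0).
\end{equation}
Fix a ball $B\Subset\{1<|x|<2\}$. Fix bump functions $0\leqslant\chi_0\in C_0^\infty(0,1)$ and $0\leqslant\chi_1\in C_0^\infty(B)$ of integral one, all of whose positive powers are smooth. Set
\[\kappa=\int\chi_1\cK(1,x)dx,\quad K=\frac{4L^\nu}\kappa,\quad\delta=\frac1{L(1+K)},\quad Q=(1,1+\delta)\times B.\]
The pulse $\Phi\in C_0^\infty(Q)$, $\Phi\geqslant0$, is defined by
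\[g_0'(\Phi)=V,\qquad V(t,x)=K\delta^{-1}\chi_0((t-1)/\delta)\chi_1(x).\]
Let $\eta\in(0,1)$ be a second number to be chosen. For $J\in\Z$ and $\theta\in[-1,1]$ define
\[F_n=\cT^{-n}(\Phi_{tt}+A\Phi_t+g_0(\Phi)),\quad\bar F=\sum_{n\in\Z}F_n,\quad F^{J,\theta}=-\sum_{n>J}F_n-\theta\eta\,\cT^{-J-1}V,\]
and put $F^{\infty,\theta}=0$. The force $\bar F$ sustains all the pulses $\cS^{-n}\Phi$. Adding $F^{J,\theta}$ switches off those with $n>J$ and inserts a seed of size $\theta\eta$. Since $[F_0]_\infty\leqslant C\varrho$, scaling and \eqref{sum} give
\begin{equation}\label{Fb}
[\bar F]_\infty+[F^{J,\theta}]_\infty\leqslant C|x|^{-b-2\alpha},\qquad\|F^{J,\theta}\|_{L^1(\R^+;L^2)}\leqslant CL^{-J(N/2-a-2\alpha)}.
\end{equation}
By \eqref{super}, the last quantity tends to zero as $J\to\infty$.

For $y\in L^1(Q)$ put
\[\mu(y)=K^{-1}\int_QVy\,dxdt,\qquad\|y\|_*=\delta^{-1}\int_Q|y|\,dxdt.\]
Thus $\mu(1)=1$ and $\mu(|y|)\leqslant\|\chi_0\|_\infty\|\chi_1\|_\infty\|y\|_*$. Let $M=|B|+2+4\kappa^{-1}\|\cK(1,\cdot)\|_{L^1(B)}$. Given $u\in L^1_{loc}([0,2]\times\R^N_*)$, $J\in\{0,1,\dots,\infty\}$ and $\theta\in[-1,1]$, define
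\[y_n=(\cS^nu-\Phi)|_Q\ \ (0\leqslant n\leqslant J),\qquad y_{J+1}=\theta\eta,\qquad y_n=0\ \ (n>J+1).\]
If $J=\infty$, only the first formula is used, and terms with index $J+1$ are omitted below. We call the triple $(u,J,\theta)$ \emph{exceptional} if
\begin{equation}\label{past}
\|y_n\|_*\leqslant M\eta\ \text{ for all }n\geqslant1,\qquad|\mu(y_1)|\leqslant\eta,
\end{equation}
and nevertheless
\begin{equation}\label{bad}
\|y_0\|_*\geqslant M\eta\qquad\text{or}\qquad|\mu(y_0)+4\mu(y_1)|\geqslant\eta.
\end{equation}

\begin{rmk}\label{Rcl}
These conditions are closed. If the triples $(u^i,J_i,\theta_i)$ are exceptional, $u^i\to u$ in $L^1_{loc}$, $J_i\to J$ and $\theta_i\to\theta$, then $(u,J,\theta)$ is exceptional.
\end{rmk}

\begin{lem}\label{Lamp}
There exist $L$ and $\eta$, depending only on $N,\alpha,p$, with the following property. Let $u$ be a model solution on $(0,2)$ with datum $0$ and force $\bar F+F^{J,\theta}+\cE$, where
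\[[\cE]_2\leqslant\eta^2|x|^{-b-2\alpha}\qquad\text{and}\qquad|x|^b[u_t]_2\in L^\infty.\]
Then $(u,J,\theta)$ is not exceptional.
\end{lem}

\begin{proof}
Assume \eqref{past}. In this proof $C_*$ depends only on $N,\alpha,p$, and $C$ may also depend on $L$. Constants depending on the bound for $|x|^b[u_t]_2$ are written $C_u$. They will not enter the choice of $L$ and $\eta$.

The pulses $\cS^{-n}\Phi$ are supported over the disjoint balls $L^{-n}B$, and $F_n=0$ for $n<0$, $t<2$. Let $\bar u=\sum_{n=0}^J\cS^{-n}\Phi$ and $z=u-\bar u$. Then $y_n=\cS^nz|_Q$ for $n\leqslant J$, and on $(0,2)\times\R^N_*$
\begin{equation}\label{zeq}
z_t+Az+\int_0^t\cN d\tau=0,\quad\cN=g_0(\bar u+z)-g_0(\bar u)-F',\quad F'=\cE-\theta\eta\,\cT^{-J-1}V.
\end{equation}
Here $[F']_2\leqslant C\eta|x|^{-b-2\alpha}$, $[z_t]_2\leqslant C_u|x|^{-b}$ and $|z(t)|\leqslant\sqrt t\,[z_t]_t$. Put
\[P=G_0(\bar u+z)-G_0(\bar u)-g_0(\bar u)z,\qquad\cR=g_0(\bar u+z)-g_0(\bar u)-g_0'(\bar u)z.\]
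We have $P\geqslant c|z|^{p+1}$, and $|\cR|=|z|^p$ where $\bar u=0$. On $Q$,
\begin{equation}\label{rem}
|\cR|\leqslant C(|z|^p+z^2),\qquad|\cR\Phi_t|\leqslant\epsilon P+C(\epsilon)z^2\quad\text{for every }\epsilon>0.
\end{equation}
For $p>2$ this follows from Taylor's formula and Young's inequality. For $p\leqslant2$, use $|\cR|\leqslant C\min\{|z|^p,\Phi^{p-2}z^2\}$ and $\Phi^{p-2}|\Phi_t|\leqslant C|V_t|$. After applying $\cS^n$, the same bounds hold on the $n$-th pulse.

\emph{Step 1: a pointwise energy inequality.} Mollify \eqref{zeq} in $x$. Locally in $\R^N_*$, the mollification $v$ of $z_t$ is absolutely continuous in $t$ and vanishes at $t=0$, and $v_t+Av$ is the mollification of $-\cN$. Multiply by $v$, use $vAv\geqslant\frac12A(v^2)$, integrate in time, and drop $\frac12v(t)^2$. We can then remove the mollification, since $z_t\in L^2(\varrho\,dxdt)$ and $\cN\in L^2_{loc}([0,2]\times\R^N_*)$. As $P_t=(g_0(\bar u+z)-g_0(\bar u))z_t+\cR\bar u_t$, we obtain, for each $t\leqslant2$,
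\[\tfrac12A\big([z_t]_t^2\big)+P(t)\leqslant Z(t):=\int_0^t|\cR\bar u_t|d\tau+[F']_t[z_t]_t\quad\text{in }\mathcal D'(\R^N_*).\]
Since $|\cS^nz|\leqslant C_u$ on $Q$ for all $n\geqslant0$, we have $Z\leqslant C_u|x|^{-2b-2\alpha}$. By \eqref{super}, Lemma \ref{Lpot} applies with $\gamma=2b$:
\begin{equation}\label{pw}
\tfrac12[z_t]_t^2+A^{-1}P(t)\leqslant A^{-1}Z(t).
\end{equation}
In particular, the scale-invariant quantity
\[X(t)^2=\sup_{\tau\leqslant t}\big\||x|^{2b}\big(\tfrac12[z_t]_\tau^2+A^{-1}P(\tau)\big)\big\|_\infty\]
is finite.

\emph{Step 2: $X(2)\leqslant C\eta$.} Let $t\in[1,2]$ and $X=X(t)$. For $1\leqslant n\leqslant J$, let $P_n,\cR_n$ be the functions $P,\cR$ formed with $\cS^n\bar u,\cS^nz$, and let $Z_n=\int_1^{1+\delta}|\cR_n\Phi_t|d\tau$. The $n$-th pulse contributes $L^{2bn}(A^{-1}Z_n)(L^nx)$ to $A^{-1}Z(t)$.

We have $|y_n|\leqslant CX$ and $A^{-1}P_n(\tau)\leqslant X^2|x|^{-2b}$ for $\tau\leqslant2$. The latter gives $\int_BP_n\,dx\leqslant CX^2$. Using the bound on the potential for $\frac12<|x|<3$, and the bound on the integral elsewhere, we get $A^{-1}(1_BP_n)\leqslant CX^2\Theta$. Splitting the Riesz kernel at a radius $r\in(0,1)$ gives
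\[A^{-1}\Big(1_B\int_1^{1+\delta}y_n^2\,d\tau\Big)\leqslant C\big(r^{2\alpha}X^2+r^{2\alpha-N}X\|y_n\|_*\big)\Theta.\]
With \eqref{rem} and \eqref{past}, it follows that for every $\epsilon>0$
\[A^{-1}Z_n\leqslant(\epsilon X^2+C(\epsilon)\eta^2)\Theta.\]
By the same bounds on $z$ and $P$, applied at each time $\tau$, the pulse $n=0$ contributes at most $C\Theta\int_1^tX(\tau)^2d\tau$. By \eqref{riesz}, the force contributes at most $C\eta X|x|^{-2b}$. Summing with \eqref{sum} and using \eqref{pw},
\[X(t)^2\leqslant C\epsilon X(t)^2+C(\epsilon)\eta^2+C\eta X(t)+C\int_1^tX(\tau)^2d\tau.\]
Fix $\epsilon$ small. Gronwall's lemma gives $X(2)\leqslant C\eta$.

\emph{Step 3: linearization.} By Step 2, $|z|\leqslant C|x|^{-b}$ and $|z|^{p+1}\in L^\infty(0,2;L^1_{loc}(\R^N))$. The pulses add at most $C|x|^{-a-2\alpha}$ to $\int_0^2|\cN|dt$, so this function lies in $L^1+L^\infty$. A cut-off at the origin, estimated as in \eqref{cut}, shows that \eqref{zeq} holds on $(0,2)\times\R^N$. Testing with the backward fractional heat flow gives Duhamel's formula
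\[z(t)=-\int_0^t\cK(t-\tau)*\big(g_0'(\bar u)z+\cR-F'\big)(\tau)\,d\tau.\]
We evaluate it on $Q$, using \eqref{ker} and \eqref{riesz}. The term $\cE$ contributes $O(\eta^2)$. The quadratic terms in the first bound of \eqref{rem}, summed over the pulses and integrated in time, are at most $C\eta^2|x|^{-a-2\alpha}$. They also contribute $O(\eta^2)$. Finally, $|z|^p\leqslant\lambda^p+C\lambda^{-1}P$ with $\lambda=\eta^{2/(p+1)}$, and $A^{-1}P\leqslant C\eta^2$ on $B$. So $|z|^p$ contributes $O(\eta^{2p/(p+1)})$. Therefore, on $Q$,
\[\Big|y_0(t,x)+\sum_{n\geqslant0}L^{-\nu n}\int_Q\cK(t-L^{-2\alpha n}\tau,x-L^{-n}\xi)\,(Vy_n)(\tau,\xi)\,d\xi d\tau\Big|\leqslant C\eta^{\frac{2p}{p+1}}.\]

For $n\geqslant1$ the kernel in this sum differs from $\cK(1,x)$ by at most $C_*/L$. As $KL^{-\nu}=4/\kappa$ and $\nu>1$, these terms add up to $4\kappa^{-1}\cK(1,x)\mu(y_1)$, with an error of at most $C_*\eta/L$. By \eqref{ker}, the term $n=0$ has $\|\cdot\|_*$-norm at most $\delta K\mu(|y_0|)\leqslant C_*\|y_0\|_*/L$. Hence
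\[e:=\big\|y_0+4\kappa^{-1}\cK(1,\cdot)\mu(y_1)\big\|_*\leqslant\frac{C_*}L\big(\|y_0\|_*+\eta\big)+C\eta^{\frac{2p}{p+1}}.\]
Also $\|y_0\|_*\leqslant e+(M-2)\eta$ and $|\mu(y_0)+4\mu(y_1)|\leqslant C_*e$. Since $\frac{2p}{p+1}>1$, choosing first $L$ large and then $\eta$ small makes $e/\eta$ as small as we wish. This excludes \eqref{bad}.
\end{proof}

The numbers $L$ and $\eta$ are now fixed.

\section{Forces generated by the initial data}\label{S5}

We now replace the force $\bar F$ by an initial displacement. We start with a single spike, for which inertia is negligible. Fix $U_0\in C_0^\infty(\{|x|<1\})$ with $0\leqslant U_0\leqslant1$ and $U_0\not\equiv0$. Let $\mathcal Y$ be the Banach space with norm $\|v/\Theta\|_\infty$.

\begin{lem}\label{Lspike}
The problem $U_t=-A^{-1}g_0(U)$, $U(0)=U_0$, has a unique solution $U\in C^1([0,\infty);\mathcal Y)$. The function $\beta(t)=\int g_0(U(t))dx$ belongs to $L^2(\R^+)$, and its dilates $\beta(\lambda\,\cdot)$, $\lambda>0$, span a dense subspace of $L^2(\R^+)$.
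\end{lem}

\begin{proof}
Since $A^{-1}\Theta^p\leqslant C\Theta$, the map $A^{-1}g_0$ is Lipschitz on bounded sets of $\mathcal Y$. This gives local existence and uniqueness. We have $U_t\in H^{2\alpha}$ and $AU_t+g_0(U)=0$. Multiply by $\psi U_t/\Theta$, where $\psi$ is a bubble. By Lemma \ref{Lpos}, on any interval $[0,T]$ of existence,
\[\int\frac{[U_t]_T^2}\Theta A\psi\,dx\leqslant2\int\frac{\psi\,G_0(U_0)}\Theta dx\leqslant C\int\psi A\Theta\,dx=C\int\Theta A\psi\,dx.\]
By \eqref{leb}, $[U_t]_T\leqslant C\Theta$ with $C$ independent of $T$. So $U$ is global. As $|g_0(U(t))|\leqslant C(t)\varrho$, we have $U_t(t,x)/\Theta(x)\to-c_N\beta(t)$ as $|x|\to\infty$. Fatou's lemma gives $\beta\in L^2(\R^+)$. Moreover $\beta$ is continuous on $[0,\infty)$ and $\beta(0)>0$.

Let $\tilde\beta(\tau)=e^{\tau/2}\beta(e^\tau)\in L^2(\R)$. Dilates of $\beta$ correspond to translates of $\tilde\beta$. By Wiener's theorem \cite{W}, the translates span a dense subspace of $L^2(\R)$ if the Fourier transform of $\tilde\beta$ is nonzero a.e. Since $|\tilde\beta|\leqslant Ce^{\tau/2}$ for $\tau<0$, the integral $\int_{-\infty}^0\tilde\beta e^{i\xi\tau}d\tau$ is holomorphic for $\operatorname{Im}\xi<1/2$. The integral $\int_0^\infty\tilde\beta e^{i\xi\tau}d\tau$ belongs to the Hardy space of the upper half-plane. Their sum is holomorphic and not identically zero in $0<\operatorname{Im}\xi<1/2$, and its nontangential limits on $\R$ equal the Fourier transform of $\tilde\beta$ a.e. By the Luzin--Privalov theorem (cf. \cite{Ko}), these limits cannot vanish on a set of positive measure.
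\end{proof}

Let $\Omega=\{1<|x|<L\}$. The map $x\mapsto\bar F(\cdot,x)$ is continuous from $\overline\Omega$ to $L^2(\R^+)$, so its range is compact. Project it onto the span of sufficiently many dilates of $\beta$. This gives $\lambda_1,\dots,\lambda_q>0$ and $\phi_1,\dots,\phi_q\in C(\overline\Omega)$ such that
\[F^\sharp(t,x)=-\sum_{i=1}^q\phi_i(x)\beta(\lambda_it)\]
satisfies $[F^\sharp-\bar F]_\infty\leqslant\eta^2L^{-b-2\alpha}$ in $\Omega$. Writing $\phi_i=(\phi_i+C)-C$ and doubling $q$, we may assume that no $\phi_i$ has a zero. Extend $F^\sharp$ by $\cT F^\sharp=F^\sharp$. Since $\cT\bar F=\bar F$,
\begin{equation}\label{Fsharp}
[F^\sharp-\bar F]_\infty\leqslant\eta^2|x|^{-b-2\alpha}\quad\text{a.e. in }\R^N.
\end{equation}

For small $d>0$, let $x_j$ be the points of $d\Z^N\cap\Omega$ at distance at least $d$ from $\partial\Omega$. Assign to $x_j$ the type $i=i(j)\in\{1,\dots,q\}$ that is congruent modulo $q$ to the first coordinate of $x_j/d$. Define a sign $\sigma_j$, a height $W_j$ and a width $\ell_j$ by
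\begin{equation}\label{par}
W_j^{p-1}\ell_j^{2\alpha}=\lambda_i,\qquad\sigma_jW_j^p\ell_j^N=q\,d^N\phi_i(x_j).
\end{equation}
As $p>\frac N{N-2\alpha}$, we have, uniformly in $j$ as $d\to0$,
\begin{equation}\label{par2}
W_j\to\infty,\qquad(\ell_j/d)^N\sim W_j^{-p}\to0,\qquad W_j\ell_j^{N-2\alpha}\sim d^N.
\end{equation}
Define the self-similar datum $\Psi_d$ and a barrier $h_d$ by
\begin{align*}
\Psi_d^0&=\sum_j\sigma_jW_jU_0\Big(\frac{x-x_j}{\ell_j}\Big),&\Psi_d(x)&=\sum_{n\in\Z}L^{na}\Psi_d^0(L^nx),\\
h_d^0&=\Theta+\sum_jW_j\Theta\Big(\frac{x-x_j}{\ell_j}\Big),&h_d(x)&=C_2\sum_{n\in\Z}L^{nb}h^0_d(L^nx).
\end{align*}
Thus $h_d$ is a countable sum of bubbles, and $Ah_d$ is understood termwise. On $|x-x_j|<\ell_j$ we have $h^0_dAh^0_d\geqslant cW_j^2\ell_j^{-2\alpha}\geqslant cW_j^{p+1}$. By this, \eqref{sum} and \eqref{Fb}, we can fix $C_2$, independent of $d,J,\theta$, so that
\begin{equation}\label{bar}
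2G_0(\Psi_d)\leqslant h_dAh_d,\qquad[F^{J,\theta}]_\infty\leqslant Ah_d.
\end{equation}
A \emph{$(d,J,\theta)$-solution} is a model solution on $(0,2)$ with datum $\Psi_d$ and force $F^{J,\theta}$ that satisfies $[u_t]_2\leqslant2h_d$.

\begin{lem}\label{Lhom}
Let $u^d$ be $(d,J_d,\theta_d)$-solutions, along a sequence with $d\to0$, $J_d\to J$ and $\theta_d\to\theta$. Then a subsequence converges in $L^1_{loc}([0,2]\times\R^N_*)$ to a model solution $u$ with datum $0$ and force $F^\sharp+F^{J,\theta}$, and $|x|^b[u_t]_2\in L^\infty$.
\end{lem}

\begin{proof}
Constants in this proof do not depend on $d$.

\emph{Step 1: compactness.} In $\Omega$ let
\[\omega_d=\sum_jW_j\Theta\Big(\frac{x-x_j}{\ell_j}\Big)1_{\{|x-x_j|<d/2\}},\qquad D_R=\bigcup_j\{|x-x_j|<R\ell_j\},\]
and extend $\omega_d$ by $\omega_d(x)=L^b\omega_d(Lx)$. If $|x-x_j|\geqslant d/2$, then by \eqref{par2}
\begin{equation}\label{far}
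W_j\Theta\Big(\frac{x-x_j}{\ell_j}\Big)\leqslant C\int_{|y-x_j|<d/2}|x-y|^{2\alpha-N}dy.
\end{equation}
The sum of the right sides over $j$ is at most $C\Theta(x)$. Together with \eqref{sum}, \eqref{par}, \eqref{par2} and $\Theta^p\leqslant\varrho$, this gives
\begin{equation}\label{om}
h_d\leqslant C(|x|^{-b}+\omega_d),\quad\int\omega_d\varrho\,dx\leqslant Cd^{2\alpha},\quad\int_{\Omega\setminus D_R}\omega_d^p\,dx\leqslant\frac C{(1+R)^{2\alpha}}\quad(R\geqslant0).
\end{equation}
Also $|D_R|\to0$ for fixed $R$, and $|\Psi_d|\leqslant C\omega_d$ in $\Omega$. Hence $|u^d|\leqslant C(1+\omega_d)$ locally in $\R^N_*$. So $g_0(u^d)$ is bounded in $L^1_{loc}$, and by \eqref{model} so is $A(u^d-\Psi_d)$.

By Lemma \ref{Lcomp} and \eqref{om}, along a subsequence, $u^d\to u$ in $L^1_{loc}$ and a.e., and $u^d-\Psi_d\to u$ in $L^1(\varrho\,dxdt)$. The part of $u^d_t$ on $\{\omega_d>|x|^{-b}\}$ tends to zero in this space, and the remaining part $v$ satisfies $[v]_2\leqslant C|x|^{-b}$. Thus $u=\int_0^tu_t\,d\tau$ with $[u_t]_2\leqslant C|x|^{-b}$.

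It remains to show that $g_0(u^d)\to g_0(u)-F^\sharp$ in distributions. The function $\cS^nu^d$ has the same datum as $u^d$, satisfies $[(\cS^nu^d)_t]_T\leqslant2h_d$ with $T=2L^{2\alpha n}$, and its force obeys the first bound in \eqref{Fb}. So it suffices to prove, for an arbitrary fixed $T$ in place of $2$, that
\begin{equation}\label{goal}
\int_0^T\!\!\int_\Omega g_0(u^d)\varphi\,dxdt\to\int_0^T\!\!\int_\Omega(g_0(u)-F^\sharp)\varphi\,dxdt\quad\text{for }\varphi\in C([0,T]\times\overline\Omega).
\end{equation}

\emph{Step 2: the profile of each spike.} Let $U^{d,j}(t,y)=\sigma_jW_j^{-1}u^d(t,x_j+\ell_jy)$. We claim that for each $R$
\begin{equation}\label{prof}
\max_j\int_0^T\!\!\int_{|y|<R}\big|g_0(U^{d,j})-g_0(U(\lambda_{i(j)}t,y))\big|\,dydt\to0.
\end{equation}
It is enough to find a convergent subsequence for any choice of indices $j=j(d)$ of a fixed type $i$. By \eqref{model} and \eqref{par}, on each bounded set of $y$ and for small $d$, we have $U^{d,j}(0)=U_0$ and
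\begin{equation}\label{cell}
\ell_j^{2\alpha}U^{d,j}_t+A\big(U^{d,j}-U^{d,j}(0)\big)+\lambda_i\int_0^tg_0(U^{d,j})d\tau=O(\ell_j^{2\alpha}/W_j).
\end{equation}
Let $h'$ be $h_d$ with the bubble $C_2W_j\Theta((x-x_j)/\ell_j)$ removed. Then
\[[U^{d,j}_t]_T(y)\leqslant2C_2\Theta(y)+2W_j^{-1}h'(x_j+\ell_jy).\]
By \eqref{far} and \eqref{sum}, $h'\leqslant C$ for $|x-x_j|<d/2$. As $h'$ is a sum of bubbles,
\[c\int h'(x_j+\ell_jy)\varrho(y)dy=\int h'A\psi_{x_j,\ell_j}dx=\int\psi_{x_j,\ell_j}Ah'\,dx\leqslant h'(x_j)\leqslant C.\]
So $W_j^{-1}h'(x_j+\ell_j\cdot)\to0$ locally uniformly and in $L^1(\varrho\,dy)$.

By Lemma \ref{Lcomp}, along a subsequence, $U^{d,j}\to\widetilde U$ a.e. and locally boundedly, with $|\widetilde U|\leqslant C\Theta$. Moreover $U^{d,j}-U^{d,j}(0)\to\widetilde U-U_0$ in $L^1(\varrho\,dydt)$. The limit of \eqref{cell} is
\[A(\widetilde U-U_0)=-\lambda_i\int_0^tg_0(\widetilde U)d\tau.\]
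Since $\mathcal Y\subset L^2$ and $A$ is injective on $L^2$, this is the integral form of $\widetilde U_t=-\lambda_iA^{-1}g_0(\widetilde U)$. Gronwall's lemma in $\mathcal Y$ gives $\widetilde U(t)=U(\lambda_it)$. This proves \eqref{prof}.

\emph{Step 3: summation.} The points of each type have density $(qd^N)^{-1}$. By \eqref{par}, \eqref{prof} and the convergence of Riemann sums,
\[\int_0^T\!\!\int_{D_R}g_0(u^d)\varphi\,dxdt\to\sum_{i=1}^q\int_0^T\!\!\int_\Omega\phi_i\varphi\Big(\int_{|y|<R}g_0(U(\lambda_it,y))dy\Big)dxdt.\]
As $R\to\infty$, the right side tends to $-\int_0^T\int_\Omega F^\sharp\varphi$. The integral of $g_0(u^d)\varphi$ over $\{x\in\Omega\setminus D_R:\omega_d\leqslant1\}$ tends to $\int_0^T\int_\Omega g_0(u)\varphi$ by dominated convergence. The integral over $\{x\in\Omega\setminus D_R:\omega_d>1\}$ is $O(R^{-2\alpha})$ by \eqref{om}. Letting $d\to0$ and then $R\to\infty$ gives \eqref{goal}.
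\end{proof}

\begin{lem}\label{Ld}
There exists $d>0$ such that $(u,J,\theta)$ is not exceptional whenever $0\leqslant J\leqslant\infty$, $|\theta|\leqslant1$ and $u$ is a $(d,J,\theta)$-solution.
\end{lem}

\begin{proof}
Otherwise there are exceptional triples along a sequence $d\to0$. By Lemma \ref{Lhom} and Remark \ref{Rcl}, they have an exceptional limit. In view of \eqref{Fsharp}, this contradicts Lemma \ref{Lamp} with $\cE=F^\sharp-\bar F$.
\end{proof}

The number $d$ is now fixed as well.

\section{Non-uniqueness}\label{S6}

We return to \eqref{1.1}. Besides Assumption \ref{A} and $p>p_\alpha$, we suppose that
\begin{equation}\label{asy}
\lim_{|s|\to\infty}\frac{g(s)}{|s|^{p-1}s}=c_g>0.
\end{equation}
Multiplying $u$ by a constant, we may take $c_g=1$. For $n_0\geqslant0$ let
\[\Psi(x)=\sum_{n\geqslant n_0}L^{na}\Psi_d^0(L^nx).\]
This function is smooth in $\R^N_*$ and supported in $|x|\leqslant L^{1-n_0}$. We have
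\begin{equation}\label{Psi}
|\Psi_d|+|x||\nabla\Psi_d|\leqslant C|x|^{-a}.
\end{equation}
Since $2a+2<a(p+1)<N$, it follows that $\Psi\in H^1\cap L^{p+1}$, and its norm tends to zero as $n_0\to\infty$.

Let $(v_0,v_1)\in\cH$. For a.e. $x_0\in\R^N$,
\begin{equation}\label{good}
\int\big(v_1^2+|\nabla v_0|^2+v_0^2+|v_0|^{p+1}+f^2\big)|x-x_0|^{2\alpha-N}dx<\infty,
\end{equation}
because the Riesz potential of an $L^1$ function is finite a.e. Translate such a point to the origin. For integers $J\geqslant0$, let $u^{J,\theta}$ be the solution of \eqref{aux} with
\[k=L^{2aJ},\qquad F=F^{J,\theta},\qquad(u_0,u_1)=(v_0+\Psi,v_1).\]

\begin{lem}\label{Lzoom}
Let $m_i\to\infty$, $J_i\geqslant m_i$, $J_i-m_i\to J\in\{0,1,\dots,\infty\}$ and $\theta_i\to\theta$. Then a subsequence of $u^i=\cS^{m_i}u^{J_i,\theta_i}$ converges in $L^1_{loc}([0,2]\times\R^N)$ to a $(d,J,\theta)$-solution.
\end{lem}

\begin{proof}
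Put $r=L^{-m_i}$ and $\varepsilon=r^{2\alpha-1}$. Both tend to zero, because $\alpha>1/2$. The function $u^i$ solves
\begin{equation}\label{zoom}
u^i_{tt}+Au^i_t+r^{2\alpha}u^i_t-\varepsilon^2\Delta u^i+g^i(u^i)=f^i+F^{J_i-m_i,\theta_i},
\end{equation}
where $g^i(s)=r^{ap}\sg_k(r^{-a}s)$ and $f^i(x)=r^{ap}f(rx)$. Let $G^i(s)=\int_0^sg^i$. Since $kr^a\to\infty$, \eqref{asy} shows that $g^i\to g_0$ locally uniformly. Moreover, for every $\epsilon>0$,
\begin{equation}\label{gi}
|g^i|^{1+1/p}\leqslant C(1+G^i),\qquad0\leqslant G^i(s)\leqslant(1+\epsilon)G_0(s)+C(\epsilon)r^{4\alpha}s^2.
\end{equation}
Let $e^i=\frac12|u^i_t|^2+\frac12\varepsilon^2|\nabla u^i|^2+G^i(u^i)$.

\emph{Step 1: the data.} We have $u^i(0)=v^i_0+\Psi_d1_{\{|x|<L^{1-n_0}/r\}}$ and $u^i_t(0)=v^i_1$, where $v_0^i=r^av_0(rx)$ and $v^i_1=r^{a+2\alpha}v_1(rx)$. By \eqref{good},
\[\int\Theta\big(|v^i_1|^2+\varepsilon^2|\nabla v^i_0|^2+r^{4\alpha}|v^i_0|^2+|v^i_0|^{p+1}+|f^i|^2\big)dx\leqslant Cr^{2b}.\]
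By \eqref{Psi}, $\Theta(|\nabla\Psi_d|^2+|\Psi_d|^{p+1})\in L^1$ and $r^{4\alpha}\int_{|x|<L/r}\Theta\Psi_d^2\,dx\leqslant Cr^{2\alpha}$. Hence, whenever $0\leqslant\phi\leqslant C\Theta$,
\begin{equation}\label{e0}
\limsup_{i\to\infty}\int\phi\,e^i(0)dx\leqslant\int\phi\,G_0(\Psi_d)dx<\infty.
\end{equation}

\emph{Step 2: compactness.} Let $\psi$ be a bubble, let $h$ be a positive constant plus a finite sum of bubbles, and put $\phi=\psi/h$. Then $\phi+|\nabla\phi|\leqslant C\Theta$. The multiplier $\phi u^i_t$ in \eqref{zoom} gives
\begin{align}
\int\phi\,e^i(t)dx+\int_0^t(Au^i_t,\phi u^i_t)d\tau\leqslant{}&\int\phi\,e^i(0)dx+C(\phi)\,\varepsilon\int_0^t\!\!\int\Theta e^i\,dxd\tau\nonumber\\
&+\int_0^t(f^i+F^{J_i-m_i,\theta_i},\phi u^i_t)d\tau.\label{we}
\end{align}
Take first $\phi=\Theta$. By \eqref{Fb}, \eqref{e0}, Lemma \ref{Lpos} and Gronwall's lemma, $\Theta e^i$ is bounded in $L^\infty(0,2;L^1)$ and $u^i_t$ is bounded in $L^2(0,2;H^\alpha_{loc})$. So, along a subsequence, $u^i\to u$ in $L^2_{loc}$ and a.e., and $\Theta^{1/2}u^i_t\to\Theta^{1/2}u_t$ weakly$^*$ in $L^\infty(0,2;L^2)$. By \eqref{gi} and Vitali's theorem, $g^i(u^i)\to g_0(u)$ in $L^1_{loc}$. Also $F^{J_i-m_i,\theta_i}\to F^{J,\theta}$ in $L^1(\R^+;L^2)$. Integrating \eqref{zoom} in time and passing to the limit, we see that $u$ is a model solution with datum $\Psi_d$ and force $F^{J,\theta}$.

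\emph{Step 3: the barrier.} Let $w=[u_t]_2$. Apply Lemma \ref{Lpos} in \eqref{we}, and let $i\to\infty$ with $\psi$ and $h$ fixed. Weak lower semicontinuity gives
\[\frac12\int w^2\Big(\frac{A\psi}h+\frac{\psi Ah}{h^2}\Big)dx\leqslant\int\frac\psi h\Big(G_0(\Psi_d)+\int_0^2|F^{J,\theta}u_t|dt\Big)dx.\]
Fix $c>0$ and let $h$ increase to $c+h_d$ through partial sums. By Fatou's lemma on the left and dominated convergence on the right, the inequality holds for $h=c+h_d$, with both sides finite. By \eqref{bar}, its right side is at most
\[\int\psi\Big(\frac12+\frac wh\Big)Ah_d\,dx\leqslant\int\psi\Big(1+\frac{w^2}{2h^2}\Big)Ah_d\,dx.\]
The last term cancels against the left side, and we are left with
\[\int\frac{w^2}{c+h_d}A\psi\,dx\leqslant2\int\psi Ah_d\,dx=2\int h_dA\psi\,dx.\]
By \eqref{leb}, $w^2\leqslant2h_d(c+h_d)$ a.e. Letting $c\to0$ gives $w\leqslant2h_d$.
\end{proof}

\begin{theorem}\label{T2}
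Let Assumption \ref{A} and \eqref{asy} hold, with $N>4\alpha$ and $p>p_\alpha$. For every $\epsilon>0$ there is a function $\Psi\in C^\infty(\R^N_*)$, depending only on $N,\alpha,p,c_g,\epsilon$, such that
\[\operatorname{supp}\Psi\subset\{|x|<\epsilon\},\qquad\|\Psi\|_{H^1}+\|\Psi\|_{p+1}<\epsilon,\]
and the following holds. Let $(v_0,v_1)\in\cH$, and let $x_0$ satisfy \eqref{good}, as almost every point does. Then, for every $T>0$, problem \eqref{1.1}-\eqref{1.2} with
\[(u_0,u_1)=(v_0+\Psi(\cdot-x_0),\,v_1)\]
has a continuum of global energy solutions that are pairwise distinct on $(0,T)$. All of them belong to $C([0,\infty);\cH)$ and satisfy \eqref{EE}. In particular, the data for which uniqueness fails are dense in $\cH$.
\end{theorem}

\begin{proof}
Normalize $c_g=1$ and $x_0=0$, and take $\Psi$ as above with $n_0$ large. There is $m_0$ such that
\begin{equation}\label{final}
(\cS^mu^{J,\theta},J-m,\theta)\ \text{ is not exceptional for any }J\geqslant m\geqslant m_0,\ |\theta|\leqslant1.
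\end{equation}
Otherwise Lemma \ref{Lzoom} and Remark \ref{Rcl} would produce an exceptional triple of the kind excluded by Lemma \ref{Ld}.

Fix $J\geqslant m_0$. Put $Y_n(\theta)=(\cS^nu^{J,\theta}-\Phi)|_Q$ for $n\leqslant J$, and $Y_{J+1}(\theta)=\theta\eta$. These depend continuously on $\theta$ in $L^1(Q)$. We construct closed intervals
\[[-1,1]=\Sigma_{J+1}\supset\Sigma_J\supset\dots\supset\Sigma_{m_0}\]
such that $\|Y_m\|_*\leqslant M\eta$ on $\Sigma_m$ and $\mu(Y_m)$ maps $\Sigma_m$ onto $[-\eta,\eta]$.

Both properties hold for $m=J+1$. Suppose that $\Sigma_{J+1},\dots,\Sigma_{m+1}$ have been found. For $\theta\in\Sigma_{m+1}$, the triple in \eqref{final} has $y_n=Y_{m+n}$ for $n\leqslant J+1-m$, so it satisfies \eqref{past}. It is not exceptional, hence
\[\|Y_m\|_*<M\eta,\qquad|\mu(Y_m)+4\mu(Y_{m+1})|<\eta\qquad\text{on }\Sigma_{m+1}.\]
Thus $\mu(Y_m)$ takes values above $3\eta$ and below $-3\eta$ on $\Sigma_{m+1}$. By continuity, it maps some closed subinterval $\Sigma_m$ onto $[-\eta,\eta]$. This completes the induction.

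Now fix $m\geqslant m_0$ with $2L^{-2\alpha m}<T$, and let $c\in[-\eta,\eta]$. For each $J\geqslant m$ there is $\theta_J$ with $\mu((\cS^mu^{J,\theta_J}-\Phi)|_Q)=c$. By \eqref{Fb} and Lemma \ref{Lex}, a subsequence of $u^{J,\theta_J}$ converges in $L^2_{loc}$, as $J\to\infty$, to a global energy solution $u^c$ of \eqref{1.1} with data $(v_0+\Psi,v_1)$. It satisfies
\[\mu\big((\cS^mu^c-\Phi)|_Q\big)=c.\]
The left side depends only on the restriction of $u^c$ to $(0,T)$. So different values of $c$ give solutions that differ on $(0,T)$. Their continuity and the energy equality follow from Theorem \ref{T1}.
\end{proof}

\begin{rmk}
(i) For $g(u)=|u|^{p-1}u$, $\alpha\in(1/2,1]$ and any $f\in L^2$, Theorems \ref{T1} and \ref{T2} show that energy solutions are unique for all data in $\cH$ if and only if $(N-4\alpha)p\leqslant N+4\alpha$. When $f=0$ and $p>p_\alpha$, uniqueness already fails for the small, compactly supported data $(\Psi,0)$.

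(ii) The proof uses \eqref{asy} to identify the small-scale limit of $g$, and $\alpha>1/2$ to make $-\Delta u$ negligible in \eqref{zoom}. It does not cover nonlinearities that are only comparable to a power, nor the case $\alpha=1/2$.
\end{rmk}

\end{document}
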